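\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathscr H}
\newcommand{\MM}{\mathscr M}

\title{Porosity and the growth of the maximal directional Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a set $V$ of $N$ directions in the plane, the $L^2$ norm of the maximal directional Hilbert transform $\HH_V$ is known to lie between constant multiples of $\sqrt{\log N}$ and $\log N$. We determine the exponent of $\log N$ that governs the $N$-point subsets of an arbitrary infinite direction set $U$. If $U$ is porous, then
\[ \|\HH_V\|_{2\to2}\le C_U\sqrt{\log N\,\log\log N} \]
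for all such subsets, and the norm of $\HH_V$ remains polylogarithmic on $L^p$ for some $p<2$. If $U$ is not porous, then it has $N$-point subsets with norm of order $\log N$ on $L^2$, and of order at least $N^{2/p-1}$ on $L^p$ for $p<2$. The same bounds hold for directional maximal averages. This answers, in the plane and up to an iterated logarithm, a question of {\L}aba, Marinelli and Pramanik.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent The Hilbert transform acts on a function of two variables along any chosen direction. Once the direction may vary from point to point, the resulting operator is tied both to Kakeya sets and to Carleson's theorem on Fourier series. The survey \cite{DPP-survey} describes these connections.

For $v\in\mathbb S^1$, put
\[
\HH_vf(z):=\frac1\pi\,\mathrm{p.v.}\int f(z-tv)\frac{dt}t,\qquad
\MM_vf(z):=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(z-tv)|\,dt.
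\]
For a finite set $V\subseteq\mathbb S^1$ of cardinality $N$, the \emph{maximal directional Hilbert transform} and the \emph{directional maximal average} are
\[ \HH_Vf:=\max_{v\in V}|\HH_vf|,\qquad \MM_Vf:=\max_{v\in V}\MM_vf. \]
Write $\|\cdot\|_{p\to p}$ for the operator norm on $L^p(\RR^2)$. Every $V$ with $N\ge2$ satisfies
\begin{equation}\label{known}
c\sqrt{\log N}\le\|\HH_V\|_{2\to2}\le C\log N.
\end{equation}
The lower bound is due to Karagulyan \cite{Kar}, and {\L}aba, Marinelli and Pramanik \cite{LMP} extended it to all $1<p<\infty$ and all dimensions. The upper bound follows from the Rademacher--Menshov theorem; see \cite{CDR,DPP-survey}. Lacunary sets of finite order attain the lower bound \cite{DD,DPP}, and equally spaced sets attain the upper bound \cite{Dem}.

In the second remark after their main theorem, the authors of \cite{LMP} ask which geometric properties of the direction set decide the rate of growth. Kim and Pramanik \cite[Section 3]{KP} likewise ask for a classification of the rates. They also ask whether lacunarity of finite order is the decisive property, as it is for the boundedness of maximal averages \cite{KLP}. For an infinite set $U\subseteq\mathbb S^1$, the problem has two parts.
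\begin{enumerate}[1.]
\item \emph{How large can $\|\HH_V\|_{2\to2}$ be for $N$-point subsets $V$ of $U$?}
\item \emph{For which $U$ does logarithmic growth persist on $L^p$ for some $p<2$?}
\end{enumerate}

Both were open even for the middle-third Cantor set. For its standard truncations, Demeter and Di Plinio \cite{DD} proved a weak $L^2$ bound of order $\sqrt{\log N}(\log\log N)^6$. Below $L^2$, Duoandikoetxea and Vargas \cite{DV} obtained bounds for radial functions, but the Kakeya sets of Bateman and Katz \cite{BK} rule out uniform bounds for maximal averages of general functions. The closest result to ours is that of Orponen and Roy \cite{OR}. If $U$ has quasi-Assouad dimension $s$, they show that the maximal average over $1\times\delta$ tubes with directions in $U$ has norm $O_\varepsilon(\delta^{-\varepsilon})$ on $L^p$ for $p\ge\max(1+s,3/2)$. This range is sharp when $s\ge1/2$. Their loss depends on $\delta$, which for a general finite direction set is unrelated to $N$.

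We show that both questions are decided by one property. A set $U\subseteq\mathbb S^1$ is \emph{porous} if there is $\alpha>0$ such that every arc $I$ contains an open arc of length $\alpha|I|$ that misses $U$. Equivalently, $U$ has Assouad dimension less than $1$. Logarithms are natural unless a base is shown.

\begin{thm}\label{main}
Let $U\subseteq\mathbb S^1$ be porous. There is $p_0\in(1,2)$ such that every $V\subseteq U$ with $\#V=N\ge16$ satisfies
\begin{align}
\|\HH_V\|_{2\to2}+\|\MM_V\|_{2\to2}&\le C_U\sqrt{\log N\,\log\log N},\label{main2}\\
\|\HH_V\|_{p\to p}+\|\MM_V\|_{p\to p}&\le C_{U,p}(\log N)^{16},\qquad p_0<p<2.\label{mainp}
\end{align}
\end{thm}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item By \eqref{known}, the $L^2$ bound for $\HH_V$ is sharp for every such $V$, except possibly for the factor $\sqrt{\log\log N}$. We do not know whether that factor can be removed.
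\item Nothing is assumed about the spacing of $V$. The theorem applies to all finite subsets of any Ahlfors regular set of dimension less than $1$.
\item The proof gives a value of $p_0$ very close to $2$, far from the range in \cite{OR}. The gain is that a power of $\delta$ is replaced by a power of $\log N$, uniformly over all lengths and widths. No Furstenberg set or sum-product estimate is used.
\item Porosity is necessary for each of these bounds, as the next theorem shows.
\end{enumerate}

\begin{thm}\label{dichotomy}
For an infinite set $U\subseteq\mathbb S^1$ and $N\ge16$, let
\[ \mathfrak h_p(N):=\sup\{\|\HH_V\|_{p\to p}:V\subseteq U,\ \#V=N\}. \]
\begin{enumerate}[(a)]
\item If $U$ is porous, then $c\sqrt{\log N}\le\mathfrak h_2(N)\le C_U\sqrt{\log N\log\log N}$.
\item If $U$ is not porous, then $c\log N\le\mathfrak h_2(N)\le C\log N$, and $\mathfrak h_p(N)\ge c_pN^{2/p-1}$ for $1<p<2$. The same holds with $\MM_V$ in place of $\HH_V$.
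\end{enumerate}
In particular, $\log\mathfrak h_2(N)/\log\log N$ always converges, and its limit is $1/2$ or $1$.
\end{thm}

\noindent For instance, the middle-third Cantor set of slopes has exponent $1/2$. The set $\{1/k:k\ge1\}$ has exponent $1$, although its Hausdorff and box dimensions are smaller. Intermediate rates do occur along specially chosen sequences of finite sets \cite{KP}. By Theorem \ref{main}, the union of such a sequence cannot be porous.

\subsection{Notation and a preliminary reduction}
Porosity is preserved by finite unions and bi-Lipschitz maps. After splitting the circle into eight arcs and rotating, we may therefore regard $U$ as a set of slopes in $[0,1]$. We write $z=(x,y)$ and $\bar\theta=(1,\theta)$, and let $\HH_\theta$ and $\MM_\theta$ act along $\bar\theta$.

If $U$ is porous, there are $d\in(0,1)$ and $C_U\ge1$ such that, for all $R\ge1$ and $r>0$,
\begin{equation}\label{cover}
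\begin{gathered}
\text{every subset of $U$ of diameter at most $r$ splits into}\\
\text{at most $C_UR^d$ sets of diameter at most $r/R$.}
\end{gathered}
\end{equation}
Indeed, if an interval is divided into $\lceil3/\alpha\rceil$ equal parts, then one part misses $U$, and this can be iterated.

The frequency variables $(\xi,\eta)$ correspond to the characters $\exp i(x\xi+y\eta)$. Fix a Schwartz function $\psi$ on $\RR$ with $\widehat\psi$ supported in $\{1/2\le|\eta|\le2\}$ and $\sum_j\widehat\psi(2^{-j}\eta)=1$ for $\eta\ne0$. Let $P$ be convolution with $\psi$ in the variable $y$. We abbreviate $L:=\log N$.

In Sections \ref{s-paths} and \ref{s-two}, implicit constants are absolute. Elsewhere they may depend on $U$ and $p$, but never on $V$.

\subsection{Overview of the proof}
The central estimate, Proposition \ref{key}, concerns one frequency scale. Let $f=Pg$ with $|g|\le\chi_F$, and consider tubes of unit width on which $f$ has average of size $\sigma$. Where the average of $|f|$ is much larger than $\sigma$, the $L^2$ bound for $\MM_V$ already gives a gain. On the remaining tubes there is little cancellation. Orthogonality would allow about $\sigma^{-1}$ of them through a typical point of $F$. We improve this to $\sigma^{\gamma-1}$ for some $\gamma>0$, in three steps.

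The first step is probabilistic (Section \ref{s-paths}). We descend from a tube to a point through shorter and shorter segments, choosing each at random in proportion to the local size of $f$. The total relative entropy of these choices is at most $\log(1/\sigma)$.

The second step is analytic (Section \ref{s-two}). Suppose that two directions at angle $\Delta$ both see almost no cancellation on a segment of length about $1/\Delta$. Then $f$ is concentrated on a short part of that segment, so the descent spends almost the maximal entropy at this scale.

The third step is combinatorial (Section \ref{s-count}). With scales in ratio $R$, each such branching of the directions costs about $\log R$ in entropy. By porosity, it produces only about $R^d$ branches. A weighted count, in the manner of Kraft's inequality, turns this into the required bound. The count incurs no fixed loss per scale. This is essential, since the number of scales is unbounded.

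The second step is a version of the familiar fact that a positive measure with a nearly maximal Fourier coefficient lives near a Bohr set. The resulting tension between branching and concentration is related in spirit to the arguments of Hochman \cite{Hoch} and of Dyatlov and Zahl \cite{DZ}. The passage from one frequency scale to Theorem \ref{main} is carried out in Section \ref{s-main} by known methods, which are credited where they occur.

\section{Iterated averages and random paths}\label{s-paths}

\subsection{Translations}
Regard $\mathcal H:=L^2(\RR,(1+|y|)^{-4}dy)$ as a real Hilbert space, with norm $\|\cdot\|$. The translations $\tau_te:=e(\cdot+t)$ satisfy $\|\tau_t\|\le(1+|t|)^2$. Let $\mathcal B\subseteq\mathcal H$ be the space of bounded functions with spectrum in $\{1/2\le|\eta|\le2\}$.

We will use the following fact several times. Let $X$ be a random vector in $\mathcal H$, let $\mu\ge\|X\|$ be a random variable, and let $e$ be a unit vector with $\langle\EE X,e\rangle=\|\EE X\|$. Then
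\begin{equation}\label{align}
\|\EE X\|\ge(1-\varepsilon)\EE\mu\quad\Longrightarrow\quad
\EE\|X-\mu e\|\le\sqrt{2\varepsilon}\,\EE\mu.
\end{equation}
This follows from $\|X-\mu e\|^2\le2\mu(\mu-\langle X,e\rangle)$ and the Cauchy--Schwarz inequality.

\begin{lemma}\label{trans}
Let $e\in\mathcal B$.
\begin{enumerate}[(a)]
\item We have $|e(0)|\lesssim\|e\|$ and $\|\tau_te-e\|\lesssim|t|(1+|t|)^2\|e\|$.
\item If $|t|\le1$ and $\beta\in\RR$, then $\|\tau_te-\beta e\|\gtrsim|t|\,\|e\|$.
\item If $0<T_0\le1$ and $T\ge T_0$, then
\[ \Bigl\|\int_{-T}^T\tau_te\,dt\Bigr\|\le(1-cT_0^2)\int_{-T}^T\|\tau_te\|\,dt. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Convolution with a kernel $k$ has norm at most $\int|k(y)|(1+|y|)^2dy$ on $\mathcal H$. Both $e$ and $e'$ are convolutions of $e$ with fixed Schwartz functions, which gives (a).

For (b), take a smooth cutoff $\chi$ that is supported in $\{1/4\le|\eta|\le3\}$ and equals $1$ near $\{1/2\le|\eta|\le2\}$. On its support,
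\[ |\exp(it\eta)-\beta|\ge|\sin t\eta|\gtrsim|t|, \]
and every derivative of $\exp(it\eta)-\beta$ is $O(|t|)$. Thus $t\chi(\eta)/(\exp(it\eta)-\beta)$ is bounded in $C^4$, uniformly in $t\ne0$ and $\beta$. Its kernel is $O((1+|y|)^{-4})$, and it maps $\tau_te-\beta e$ to $te$.

For (c), divide $[-T,T]$ into intervals with lengths in $[T_0/2,1]$. It suffices to treat one of them, say $I$, and we may assume $e\neq0$. On $I$ the norms $\|\tau_te\|$ are comparable. Suppose that $\|\int_I\tau_te\|\ge(1-\varepsilon)\int_I\|\tau_te\|$. By \eqref{align} and Chebyshev's inequality, there are $t_1,t_2$ in the first and last thirds of $I$ at which $\tau_te/\|\tau_te\|$ is within $O(\sqrt\varepsilon)$ of one fixed unit vector. Hence
\[ \|\tau_{t_2}e-\beta\tau_{t_1}e\|\lesssim\sqrt\varepsilon\,\|\tau_{t_1}e\| \]
for some real $\beta$. Part (b) now gives $\sqrt\varepsilon\gtrsim|I|$.
\end{proof}

\subsection{Averages along a line}\label{ss-av}
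Let $F\subseteq\RR^2$ have finite measure, let $g$ be a Borel function with $|g|\le\chi_F$, and let $f=cPg$. We record the whole vertical profile of $f$ at each point by setting
\[ \mathbf f(x,y):=f(x,y+\cdot)\in\mathcal B,\qquad w:=\|\mathbf f\|. \]
Minkowski's inequality gives $w(x,y)\lesssim c\int|g(x,y+t)|(1+|t|)^{-2}dt$. For a suitable absolute constant $c>0$, we therefore have
\begin{equation}\label{w}
0\le w\le1,\qquad \int w^2\le\int w\le|F|.
\end{equation}

Fix an integer $R\ge8$. Let $s_1,s_2,\dots$ be independent, with $s_j$ uniform on $[-R^j,R^j]$. Put $S_0=0$ and $S_j=s_1+\dots+s_j$, so that $|S_j|\le2R^j$. For a slope $\theta$, define
\[ A_jh(z):=\EE h(z+s_j\bar\theta),\qquad A_{j,i}:=A_j\cdots A_{i+1}, \]
where $A_{j,j}$ is the identity. Starting from $u_0=\mathbf f$ and $w_0=m_0=w$, set
\[
u_j:=A_ju_{j-1},\quad w_j:=A_jw_{j-1},\quad
\bar m_j:=A_jm_{j-1},\quad m_j:=\tfrac12(\|u_j\|+\bar m_j).
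\]
We add a superscript $\theta$ when two slopes are present. The function $m_j$ majorizes $\|u_j\|$ and retains some memory of the shorter scales. By induction,
\begin{gather}
\|u_j\|\le m_j\le\bar m_j\le\min(2m_j,w_j),\qquad A_{j,i}m_i\le2^{j-i}m_j,\label{basic}\\
m_j=2^{-j}A_{j,0}\|u_0\|+\sum_{i=1}^j2^{i-j-1}A_{j,i}\|u_i\|.\label{expand}
\end{gather}
Moreover, $u_j(z+(0,t))=\tau_tu_j(z)$. A vertical shift by $t$ thus changes $m_j$, $\bar m_j$ and $w_j$ by a factor of at most $(1+|t|)^2$.

For fixed $z$ and $j$, let $X_i:=u_i(z+(S_j-S_i)\bar\theta)$. Then $X_i=\EE[X_0\mid s_{i+1},\dots,s_j]$. For a scalar- or operator-valued function $\Phi$, telescoping gives
\begin{equation}\label{telescope}
\EE[\Phi(S_j)X_0]=\Phi(0)X_j+\sum_{i=0}^{j-1}\EE\bigl[\bigl(\Phi(S_j-S_i)-\Phi(S_j-S_{i+1})\bigr)X_i\bigr].
\end{equation}
The identity also holds with every $X_i$ replaced by $X_i-e$, for a fixed vector $e$.

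\subsection{Choice of the path measure}
Let $j\ge1$ and $m_j(z)>0$. The function
\[ \rho(s):=m_{j-1}(z+s\bar\theta)/\bar m_j(z) \]
is a probability density with respect to the law of $s_j$. Define
\begin{align*}
D_j(z)&:=\log\frac{\bar m_j(z)}{m_j(z)},&
K_j(z)&:=\EE[\rho(s_j)\log\rho(s_j)],\\
\omega_j(z)&:=\EE\|u_{j-1}(z+s_j\bar\theta)-u_j(z)\|,&
O_j(z)&:=\frac1{m_j(z)}\sum_{i=1}^jR^{i-j}A_{j,i}\omega_i(z).
\end{align*}
All four are nonnegative, and we set them equal to zero where $m_j=0$. Here $D_j\le\log2$ measures cancellation, $K_j$ measures concentration, and $\omega_j$ and $O_j$ measure oscillation.

Since $\|u_j\|=2m_j-\bar m_j$, we have
\begin{equation}\label{uD}
\|u_j\|\ge(1-2D_j)\bar m_j.
\end{equation}
By \eqref{align}, there is thus a unit vector $e\in\mathcal B$ such that
\begin{equation}\label{align2}
\EE\|u_{j-1}(z+s_j\bar\theta)-m_{j-1}(z+s_j\bar\theta)e\|\le2\sqrt{D_j(z)}\,\bar m_j(z).
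\end{equation}
Pinsker's inequality gives $\EE|\rho-1|\le\sqrt{2K_j}$. Hence $u_{j-1}(z+s_j\bar\theta)$ lies within $O(\sqrt{D_j+K_j}\,m_j)$ of the fixed vector $\bar m_j(z)e$ on average, and
\begin{equation}\label{omega}
\omega_j\lesssim\sqrt{D_j+K_j}\,m_j.
\end{equation}

A \emph{path} of slope $\theta$ and height $n$ from $z$ is the sequence
\[ z_n=z,\qquad z_{j-1}=z_j+s_j\bar\theta\quad(1\le j\le n). \]
Given $0<\gamma\le1/4$ and $0<\sigma,\kappa\le1/2$, call a path \emph{good} if $m_j(z_j)>0$ for $0\le j\le n$ and
\begin{equation}\label{good}
\begin{gathered}
\sum_{j=1}^nK_j(z_j)\le(1+\gamma)\log\frac1\sigma,\qquad
\sum_{j=1}^nD_j(z_j)\le\frac8\gamma\log\frac1\kappa,\\
\sum_{j=1}^nO_j(z_j)^2\le\frac{C_1}\gamma\log\frac1{\sigma\kappa}.
\end{gathered}
\end{equation}
Here $C_1$ is a sufficiently large absolute constant.

\begin{lemma}\label{entropy}
If $m_n(z)\ge\sigma$ and $m_n(z)\ge\kappa w_n(z)$, then the random path from $z$ satisfies
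\[ \EE[w(z_0)\chi_{\mathrm{good}}]\ge\frac\gamma4\,m_n(z). \]
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the original law of the steps. Define a new law $\mathbb Q$ by choosing $s_n,\dots,s_1$ in turn, each with the density $\rho$ at the current point. Under $\mathbb Q$, all $m_j(z_j)$ are positive almost surely. On that event,
\begin{equation}\label{density}
\frac{d\mathbb Q}{d\mathbb P}=\prod_{j=1}^n\frac{m_{j-1}(z_{j-1})}{\bar m_j(z_j)}
=\frac{w(z_0)}{m_n(z)}\exp\Bigl(-\sum_jD_j(z_j)\Bigr).
\end{equation}
This density is at most $1/\sigma$. The chain rule for relative entropy gives $\EE_{\mathbb Q}\sum K_j\le\log(1/\sigma)$. We also have $\EE_{\mathbb Q}\exp(\sum D_j)\le w_n(z)/m_n(z)$, so Jensen's inequality gives $\EE_{\mathbb Q}\sum D_j\le\log(1/\kappa)$.

Next put $\delta_i=D_i(z_i)+K_i(z_i)$. We use \eqref{omega}, the analogue of \eqref{density} between levels $j$ and $i$, and the bound $D_l\le\log2$. They give
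\[ A_{j,i}\omega_i(z_j)\lesssim2^{j-i}m_j(z_j)\,\EE_{\mathbb Q}[\sqrt{\delta_i}\mid z_j]. \]
By the Cauchy--Schwarz inequality,
\[ O_j(z_j)^2\lesssim\sum_{i\le j}(2/R)^{j-i}\,\EE_{\mathbb Q}[\delta_i\mid z_j]. \]
Summing in $j$, we get $\EE_{\mathbb Q}\sum O_j^2\lesssim\log(1/\sigma\kappa)$.

By Markov's inequality, the first condition in \eqref{good} holds with $\mathbb Q$-probability at least $\gamma/(1+\gamma)\ge\gamma/2$. Each of the other two fails with probability at most $\gamma/8$. Thus $\mathbb Q(\mathrm{good})\ge\gamma/4$. The lemma follows, since \eqref{density} is at most $w(z_0)/m_n(z)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{dichotomy}}\label{s-main}

\subsection{The ingredients of the proof}
We use the directional form of the grand maximal function of Fefferman and Stein \cite{FS}:
\[
f^*_\theta(z):=\sup_\varphi\Bigl|\int f(z+t\bar\theta)\varphi(t)\,dt\Bigr|,\qquad
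f_V^*:=\max_{\theta\in V}f_\theta^*.
\]
The supremum is over all $r>0$ and all functions $\varphi$ on $\RR$ that are supported in $[-r,r]$ and have Lipschitz constant at most $r^{-2}$. Clearly $f_V^*\le2\MM_Vf$, but $f_V^*$ also detects cancellation.

\begin{prop}\label{key}
Let $U\subseteq[0,1]$ be porous. There is $p_0\in(1,2)$ such that, for $p_0<p\le2$ and every $V\subseteq U$ with $\#V=N\ge16$,
\[ \|(Pg)_V^*\|_p\lesssim L^2\|g\|_p. \]
\end{prop}

\begin{lemma}\label{compare}
Let $V\subseteq[0,1]$ be any set with $\#V=N\ge16$. Let $1<p\le2$ and $\nu=4+\log_2N$. Then
\begin{enumerate}[(a)]
\item $\|\HH_Vf\|_p\lesssim L\|f_V^*\|_p$ for $f\in L^p$;
\item $\|(\sum_k(\HH_Vf_k)^\nu)^{1/\nu}\|_p\lesssim L\,\|\MM_V\|_{p\to p}\|(\sum_k|f_k|^\nu)^{1/\nu}\|_p$;
\item $\|\MM_V\|_{p\to p}\lesssim L^2\|\HH_V\|_{p\to p}$.
\end{enumerate}
\end{lemma}

These are proved in Sections \ref{s-key} and \ref{s-compare}, respectively. We also need three published results. Let $\Pi_k$ be the usual smooth Littlewood--Paley projections to $\{2^{k-1}\le|(\xi,\eta)|\le2^{k+1}\}$.
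\begin{itemize}
\item Katz \cite{Katz} proved that, for every set of $N$ directions,
\begin{equation}\label{katz}
\|\MM_V\|_{L^2\to L^{2,\infty}}\lesssim\sqrt L,\qquad\|\MM_V\|_{2\to2}\lesssim L.
\end{equation}
\item Lacey and Li \cite{LL} proved that $f\mapsto\sup_{v\in\mathbb S^1}|\HH_v\Pi_0f|$ maps $L^2$ to $L^{2,\infty}$, and $L^p$ to itself for $2<p<\infty$.
\item For $1<p<\infty$,
\begin{equation}\label{cww}
\|\HH_Vf\|_p\lesssim\sqrt L\,\Bigl\|\Bigl(\sum_k(\HH_V\Pi_kf)^2\Bigr)^{1/2}\Bigr\|_p.
\end{equation}
This consequence of the Chang--Wilson--Wolff inequality \cite{CWW} originates in \cite{GHS,Dem}. The form used here is in \cite[Section 3.1]{DD}.
\end{itemize}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key} and Lemma \ref{compare}]
Fix $p\in(p_0,2)$. We first show that
\begin{equation}\label{annulus}
\|\HH_V\Pi_kf\|_p\lesssim L^3\|f\|_p.
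\end{equation}
By dilation, we may take $k=0$. Write $\Pi_0f$ as a sum of boundedly many terms given by dyadic dilates of $P$, plus a remainder with frequency support in $|\eta|\le1/8$. The former are handled by Proposition \ref{key} and Lemma \ref{compare}(a). On the frequency support of the remainder we have $|\xi|>|\eta|$, so all the operators $\HH_\theta$ agree there with $\HH_0$. This proves \eqref{annulus}.

To sum over annuli, we use a bootstrapping argument of the kind found in \cite{NSW,Carb}. Put $Y=\|\HH_V\|_{p\to p}$, which is finite and at least $1$. Consider the map $(f_k)\mapsto(\HH_V\Pi_kf_k)$. By \eqref{annulus}, its norm on $L^p(\ell^p)$ is $O(L^3)$.

The map $(f_k)\mapsto(\Pi_kf_k)$ is bounded on $L^p(\ell^p)$ and $L^p(\ell^\infty)$ by the Hardy--Littlewood theorem, and hence uniformly on $L^p(\ell^\nu)$. Lemma \ref{compare}(b) and (c) therefore show that the first map has norm $O(L^3Y)$ on $L^p(\ell^\nu)$.

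Linearize the maxima and interpolate. Since $\nu\ge4$, the weight of the $\ell^p$ estimate at the exponent $2$ is
\[ \frac{1/2-1/\nu}{1/p-1/\nu}\ge\frac14. \]
So the norm on $L^p(\ell^2)$ is $O(L^3Y^{3/4})$. By \eqref{cww} and the Littlewood--Paley inequality, $Y\lesssim L^{7/2}Y^{3/4}$. Thus $Y\lesssim L^{14}$, and Lemma \ref{compare}(c) completes the proof of \eqref{mainp}.

For $p=2$, we use Str\"omberg's interpolation argument \cite{Str}. Suppose that a sublinear operator $T$ has weak $(2,2)$ constant at most $B\ge1$, and norm at most $\Lambda\ge2$ on both $L^p$ and $L^4$. Then
\begin{equation}\label{interp}
\|T\|_{2\to2}\lesssim B\sqrt{\log\Lambda}.
\end{equation}
To see this, estimate $|\{|Tf|>3\lambda\}|$ by cutting $f$ at the heights $\lambda/Q$ and $Q\lambda$. Use the $L^4$, weak $L^2$ and $L^p$ bounds on the three parts, and integrate against $\lambda\,d\lambda$. The result is
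\[ \|Tf\|_2^2\lesssim(\Lambda^4Q^{-2}+B^2\log Q+\Lambda^pQ^{p-2})\|f\|_2^2. \]
The choice $Q=\Lambda^{4/(2-p)}$ gives \eqref{interp}.

Apply \eqref{interp} to $\HH_V\Pi_k$, using \eqref{annulus} and the theorem of Lacey and Li. We obtain
\[ \|\HH_V\Pi_k\|_{2\to2}\lesssim\sqrt{\log L}. \]
By \eqref{cww} and Plancherel's theorem, $\|\HH_V\|_{2\to2}\lesssim\sqrt{L\log L}$. For $\MM_V$, apply \eqref{interp} directly, using \eqref{katz}, \eqref{mainp} and the trivial bound on $L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Part (a) and the upper bounds in (b) follow from Theorem \ref{main}, \eqref{known} and \eqref{katz}. The lower bounds in (b) come from the standard radial examples; compare \cite{Dem}. We may assume that $N$ is large.

As $U$ is not porous, there is an interval whose $N$ equal open subintervals all meet $U$. Let $V$ contain one point of $U$ from each. Affine changes of slope are induced by linear maps of the plane and do not change the operator norms. So we may take the interval to be $[0,1]$.

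If $0\le y\le x\le N$ and $x>0$, then for some $\theta\in V$ the line of slope $\theta$ through $(x,y)$ meets the vertical axis at a height $h$ with $|h|\le1$.

Take $f(z)=|z|^{-1}$ for $1\le|z|\le\sqrt N$, and $f=0$ elsewhere. Then $\|f\|_2^2\approx L$, and $f(t,h+\theta t)\ge1/(3t)$ for $1\le t\le\sqrt N/3$. If $x\ge2\sqrt N$, the Hilbert kernel has constant sign on the support of $f$. Hence both $\HH_Vf$ and $\MM_Vf$ are at least $cL/x$ on the region $2\sqrt N\le x\le N$, $0\le y\le x$. Their squared $L^2$ norms are therefore at least $cL^3$, as required.

For $p<2$, let $f$ be the characteristic function of the disc $|z|\le3$. Both operators are then at least $c/N$ on the region $N/2\le x\le N$, $0\le y\le x$. This gives the bound $c_pN^{2/p-1}$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s-key}

\subsection{Main steps}
We keep the notation of Section \ref{s-paths}. A triple $(\theta,j,z)$ with $j\ge1$ and $m_j^\theta(z)>0$ is called
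\[
\text{\emph{coherent} if }D_j^\theta(z)\le R^{-12},\qquad
\text{\emph{concentrated} if }K_j^\theta(z)\ge\log R-C_0.
\]
The absolute constant $C_0$ is determined by the following lemma.

\begin{lemma}\label{two}
There is an absolute constant $C_0$ such that the following holds for all sufficiently large $R$. Suppose that $T:=|\theta'-\theta|R^j\ge R^{-2}$, and that $z'=z+(0,t)$ with $|t|\le2T$. Assume that $m_j^\theta(z)>0$ and that $(\theta',j,z')$ is coherent.
\begin{enumerate}[(a)]
\item We have $O_j^\theta(z)\gtrsim R^{-4}(1+T)^{-16}$.
\item If $T\le1/2$ and $(\theta,j,z)$ is also coherent, then $(\theta,j,z)$ is concentrated.
\end{enumerate}
\end{lemma}

The next lemma is the only place where porosity is used. With $d$ and $C_U$ as in \eqref{cover}, put
\[ a:=\log(2C_UR^d). \]

\begin{lemma}\label{count}
Given an integer $R\ge8$ and $c_*,\epsilon>0$, there is $B>0$ with the following property. Let $b\ge0$ be an integer and let $\Theta\subseteq U$ be finite. Suppose that each $\theta\in\Theta$ is assigned
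\begin{itemize}
\item an integer $n_\theta\ge1$;
\item sets $\mathcal N_\theta,\mathcal C_\theta\subseteq\{1,\dots,n_\theta\}$ with $\#\mathcal N_\theta\le b$;
\item numbers $o_j(\theta)\ge0$, $j\ge1$, that vanish for $j>n_\theta$.
\end{itemize}
Assume the following for all distinct $\theta,\theta'\in\Theta$, where $n=\min(n_\theta,n_{\theta'})$.
\begin{enumerate}[(i)]
\item $|\theta-\theta'|\ge R^{b-n}$.
\item If $1\le j\le n$, $j\notin\mathcal N_{\theta'}$ and $T:=|\theta-\theta'|R^j\ge R^{-2}$, then $o_j(\theta)\ge c_*(1+T)^{-32}$.
\item If, in the situation of (ii), also $T\le1/2$ and $j\notin\mathcal N_\theta$, then $j\in\mathcal C_\theta$.
\end{enumerate}
Then
\[
\sum_{\theta\in\Theta}\exp\Bigl(-a\,\#\mathcal C_\theta-B\,\#\mathcal N_\theta-\epsilon\sum_jo_j(\theta)\Bigr)\le2R.
\]
\end{lemma}

These lemmas are proved in Sections \ref{s-two} and \ref{s-count}. We now fix the parameters. Set $\gamma=(1-d)/4$, and choose $R$ large enough for Lemma \ref{two} and so that
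\begin{equation}\label{Rchoice}
0<a\le(1-3\gamma)(\log R-C_0).
\end{equation}
This is possible because $a=(1-4\gamma)\log R+\log(2C_U)$.

\subsection{The tube estimate}
For $0<\sigma,\kappa\le1/2$, let $E(\sigma,\kappa)$ be the set of points $z$ such that, for some $\theta\in V$ and $n\ge1$,
\begin{equation}\label{tube}
\bar m_{n+1}^\theta(z)\ge16\sigma,\qquad w_{n+1}^\theta(z)\le\frac\sigma{4\kappa}.
\end{equation}

\begin{lemma}\label{tubes}
There is $B_2>0$, depending only on $U$, such that
\[ |E(\sigma,\kappa)|\lesssim\kappa^{-B_2}\sigma^{\gamma-2}|F|. \]
\end{lemma}

\noindent The number of directions does not appear in this estimate.

\begin{proof}
To each triple $(z,\theta,n)$ satisfying \eqref{tube}, attach the tube
\[ \mathcal T:=\{z+t\bar\theta+(0,h):|t|\le R^{n+1},\ |h|\le1\}. \]
Let $\mathcal T^+$ be the concentric tube of the same width and twice the length. A vertical shift of size at most $1$ costs a factor of at most $4$. So the average of $m_n$ over $\mathcal T$ is at least $4\sigma$, and that of $w_n$ is at most $\sigma/\kappa$.

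Let $\mathcal T^\circ$ be the subset of $\mathcal T$ where $m_n\ge\sigma$ and $m_n\ge\kappa w_n$. The integral of $m_n$ over $\mathcal T\setminus\mathcal T^\circ$ is at most $2\sigma|\mathcal T|$, so
\begin{equation}\label{core}
\int_{\mathcal T^\circ}m_n\ge2\sigma|\mathcal T|.
\end{equation}

Put $b=\lceil8\gamma^{-1}R^{12}\log(1/\kappa)\rceil$. Call a family of these tubes \emph{separated} if any two distinct members with $\mathcal T_1^+\cap\mathcal T_2^+\ne\emptyset$ satisfy
\[ |\theta_1-\theta_2|\ge R^{b-\min(n_1,n_2)}. \]
We claim that every finite separated family obeys
\begin{equation}\label{sepbound}
\sum_{\mathcal T}|\mathcal T|\lesssim\kappa^{-B_1}\sigma^{\gamma-2}|F|
\end{equation}
for some $B_1$ depending only on $U$.

We use the same random steps $\mathbf s=(s_j)$ for all tubes. For a tube with parameters $\theta$ and $n$, the path ending at $z_0$ is $z_j^\theta=z_0-S_j\bar\theta$, $0\le j\le n$. Let $\mathbf n(z_0,\mathbf s)$ be the number of tubes for which this path is good and starts in $\mathcal T^\circ$. Apply Lemma \ref{entropy} at each point of $\mathcal T^\circ$, integrate, and change variables from $z_n$ to $z_0$. By \eqref{core},
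\begin{equation}\label{double}
\frac\gamma2\,\sigma\sum_{\mathcal T}|\mathcal T|\le\EE\int w(z_0)\,\mathbf n(z_0,\mathbf s)\,dz_0.
\end{equation}

Now fix $z_0$ and $\mathbf s$. Every tube counted by $\mathbf n(z_0,\mathbf s)$ has $z_0\in\mathcal T^+$. The slopes of these tubes are therefore distinct, and they form a set $\Theta$ satisfying condition (i) of Lemma \ref{count}. For $\theta\in\Theta$, let $\mathcal N_\theta$ consist of the levels $j$ at which $(\theta,j,z_j^\theta)$ is not coherent. Let $\mathcal C_\theta$ consist of those at which it is concentrated, and put $o_j(\theta)=O_j^\theta(z_j^\theta)^2$.

The points $z_j^\theta$ and $z_j^{\theta'}$ differ by a vertical shift of size $|(\theta-\theta')S_j|\le2|\theta-\theta'|R^j$. Lemma \ref{two} thus gives conditions (ii) and (iii), with $c_*=cR^{-8}$. Take $\epsilon=\gamma^2/C_1$. By \eqref{good} and \eqref{Rchoice},
\[
a\,\#\mathcal C_\theta\le(1-2\gamma)\log\frac1\sigma,\qquad
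\#\mathcal N_\theta\le b,\qquad
\epsilon\sum_jo_j(\theta)\le\gamma\log\frac1{\sigma\kappa}.
\]
Lemma \ref{count} now yields
\[
\mathbf n(z_0,\mathbf s)\le2R\exp(Bb)\,\kappa^{-\gamma}\sigma^{\gamma-1}\lesssim\kappa^{-B_1}\sigma^{\gamma-1}.
\]
Together with \eqref{double} and \eqref{w}, this proves \eqref{sepbound}.

Applied to a single tube, \eqref{sepbound} shows that the values of $n$ that occur are bounded. Select a separated family greedily, each time adding a tube with the largest possible $n$. The process stops, again by \eqref{sepbound}.

Consider an unselected tube $\mathcal T'$, with parameters $(z',\theta',n')$. There is a selected tube $\mathcal T$ with
\[ n\ge n',\qquad\mathcal T^+\cap(\mathcal T')^+\ne\emptyset,\qquad|\theta-\theta'|<R^{b-n'}. \]
The horizontal distance from $z'$ to the centre of $\mathcal T$ is then at most $4R^{n+1}$. Its vertical distance from the axis of $\mathcal T$ is at most $2+2R^{b+1}$. Hence $|E(\sigma,\kappa)|\lesssim R^b\sum|\mathcal T|$, where the sum is over the selected tubes. Since $R^b$ is bounded by a constant times a fixed power of $1/\kappa$, the lemma follows.
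\end{proof}

\subsection{Proof of Proposition \ref{key}}
\begin{proof}
Let $f=cPg$ be as in Section \ref{ss-av}. We first check that
\begin{equation}\label{grand}
f_\theta^*\lesssim\MM_0w+\sup_{j\ge2}\bar m_j^\theta,
\end{equation}
where $\MM_0$ acts horizontally. Let $\varphi$ be a test function associated with the radius $r$, so that $|\varphi|\le1/r$.

If $r\le R$, then Lemma \ref{trans}(a) gives $|f(z+t\bar\theta)|\lesssim w(x+t,y)$ for $|t|\le r$. In this case the first term of \eqref{grand} suffices.

If $r>R$, choose $j\ge2$ with $R^{j-1}/2<r\le R^j/2$. Since $|S_{j-1}|\le R^j/2$, the density of $S_j$ equals $1/(2R^j)$ on $[-r,r]$. By \eqref{telescope} and \eqref{basic},
\begin{align*}
\Bigl\|\int\mathbf f(z+t\bar\theta)\varphi(t)\,dt\Bigr\|
&=2R^j\|\EE[\varphi(S_j)X_0]\|\\
&\le2R^j\Bigl(\frac1r+\frac1{r^2}\sum_{i=0}^{j-1}R^{i+1}2^{j-i}\Bigr)m_j(z)\lesssim\bar m_j(z).
\end{align*}
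Evaluating the profile at $0$ by Lemma \ref{trans}(a), we obtain \eqref{grand}.

We also have $w_j^\theta\le2\MM_\theta w$. For a suitable constant $C$, it follows that
\[
\{f_V^*>C\sigma\}\subseteq\{\MM_0w>\sigma\}\cup E(\sigma,\kappa)\cup\{\MM_Vw>\sigma/(8\kappa)\}.
\]
By the one-dimensional weak $(1,1)$ inequality, Lemma \ref{tubes}, \eqref{katz} and \eqref{w},
\[
|\{f_V^*>C\sigma\}|\lesssim\bigl(\sigma^{-1}+\kappa^{-B_2}\sigma^{\gamma-2}+L^2\kappa^2\sigma^{-2}\bigr)|F|.
\]
Choose
\[ \kappa=\tfrac12\sigma^{\gamma/(B_2+2)},\qquad p_0=2-\frac{2\gamma}{B_2+2}. \]
The right side is then $O(L^2\sigma^{-p_0}|F|)$ for $\sigma\le1/2$. For larger $\sigma$ the set is empty, provided that $C$ is large enough.

Thus the sublinear operator $g\mapsto(Pg)_V^*$ is of restricted weak type $(p_0,p_0)$, with constant $O(L^{2/p_0})$. It is also bounded on $L^\infty$, uniformly in $V$. The Marcinkiewicz interpolation theorem completes the proof.
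\end{proof}

\section{Two directions: Proof of Lemma \ref{two}}\label{s-two}

\subsection{Changing the slope}
Write $\Delta=\theta'-\theta$. In this section the operators $A_{j,i}$ always act along $\bar\theta$.

\begin{lemma}\label{switch}
Let $j\ge0$, $T=|\Delta|R^j$ and $e\in\mathcal B$. At every point,
\begin{equation}\label{sw1}
\bigl\|(u_j^{\theta'}-\EE\tau_{\Delta S_j}e)-(u_j^\theta-e)\bigr\|
\lesssim T(1+T)^4\sum_{i=0}^{j-1}R^{i+1-j}A_{j,i}\|u_i^\theta-e\|.
\end{equation}
Moreover,
\begin{equation}\label{sw2}
\|u_j^{\theta'}-u_j^\theta\|\lesssim T(1+T)^4m_j^\theta,\qquad
m_j^{\theta'}\lesssim(1+T)^7m_j^\theta.
\end{equation}
\end{lemma}

\begin{proof}
We have $u_j^{\theta'}(z)=\EE\tau_{\Delta S_j}X_0$. Apply \eqref{telescope} to $X_i-e$, with $\Phi(t)=\tau_{\Delta t}$. By Lemma \ref{trans}(a), the $i$th difference of $\Phi$ has norm $O(TR^{i+1-j}(1+T)^4)$ on $\mathcal B$. This proves \eqref{sw1}. Taking $e=0$ and using \eqref{basic} gives the first part of \eqref{sw2}.

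For the second part, expand $m_j^{\theta'}$ by \eqref{expand}. Replacing the outer averages along $\bar\theta'$ by averages along $\bar\theta$ involves vertical shifts of size at most $2T$. It therefore costs a factor of at most $(1+2T)^2$. By the first part of \eqref{sw2},
\[ \|u_i^{\theta'}\|\le\|u_i^\theta\|+CR^{i-j}(1+T)^5m_i^\theta. \]
The first terms on the right add up to $m_j^\theta$. By \eqref{basic}, the second terms contribute at most $C(1+T)^5\sum_{i\le j}R^{i-j}m_j^\theta$.
\end{proof}

\subsection{Proof of Lemma \ref{two}}
\begin{proof}
For $|s|\le R^j$, put
\begin{align*}
X(s)&=u_{j-1}^\theta(z+s\bar\theta),&\mu(s)&=m_{j-1}^\theta(z+s\bar\theta),\\
X'(s)&=u_{j-1}^{\theta'}(z'+s\bar\theta'),&\mu'(s)&=m_{j-1}^{\theta'}(z'+s\bar\theta').
\end{align*}
Expectations below are taken over $s=s_j$, except in the definition of $e_1$. Write $\bar m=\EE\mu$ and $\bar m'=\EE\mu'$. We will use the identity
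\begin{equation}\label{shift}
X'(s)=\tau_{t+\Delta s}\,u_{j-1}^{\theta'}(z+s\bar\theta),\qquad|t+\Delta s|\le3T.
\end{equation}

For (a), apply \eqref{sw1} at level $j-1$ and at the point $z+s\bar\theta$, with $e=u_j^\theta(z)$. By \eqref{shift},
\[ X'(s)=\tau_{\Delta s}e_1+\mathcal E(s),\qquad e_1:=\tau_t\EE\tau_{\Delta S_{j-1}}e\in\mathcal B, \]
where
\[
\EE\|\mathcal E\|\lesssim(1+T)^7\sum_{i=0}^{j-1}R^{i+1-j}A_{j,i}\|u_i^\theta-e\|(z).
\]
The triangle inequality gives $A_{j,i}\|u_i^\theta-e\|(z)\le\sum_{l=i+1}^jA_{j,l}\omega_l^\theta(z)$. Exchanging the two sums, we find that
\begin{equation}\label{err}
\EE\|\mathcal E\|\lesssim(1+T)^7O_j^\theta(z)\,m_j^\theta(z).
\end{equation}

On the other hand, $\Delta s$ is uniform on $[-T,T]$. Use coherence together with \eqref{uD}, and then Lemma \ref{trans}(c) with $T_0=R^{-2}$:
\begin{align*}
(1-2R^{-12})\bar m'\le\|\EE X'\|
&\le(1-cR^{-4})\EE\|\tau_{\Delta s}e_1\|+\EE\|\mathcal E\|\\
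&\le(1-cR^{-4})\bar m'+2\EE\|\mathcal E\|.
\end{align*}
For large $R$, this forces $\EE\|\mathcal E\|\gtrsim R^{-4}\bar m'$. By \eqref{sw2}, with the two slopes exchanged,
\[ \bar m'\ge m_j^{\theta'}(z')\gtrsim(1+T)^{-9}m_j^\theta(z). \]
Comparison with \eqref{err} proves (a).

For (b), we have $T\le1/2$. Then \eqref{shift} and \eqref{sw2} at level $j-1$ give
\begin{equation}\label{close}
\mu'(s)\approx\mu(s),\qquad\|X'(s)-\tau_{t+\Delta s}X(s)\|\lesssim(T/R)\,\mu(s).
\end{equation}
Both triples are coherent. By \eqref{align2}, there are unit vectors $e,e'\in\mathcal B$ with
\[ \EE\bigl(\|X-\mu e\|+\|X'-\mu'e'\|\bigr)\lesssim R^{-6}\bar m. \]
Let $G$ be the set of $s$ for which $\mu(s)>0$ and the expression in parentheses is at most $R^{-3}\mu(s)$. With $\rho=\mu/\bar m$, Chebyshev's inequality gives
\begin{equation}\label{massG}
\EE[\rho\chi_G]\ge1-CR^{-3}.
\end{equation}
Since $R^{-3}\le T/R$, it follows from \eqref{close} that
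\[
\Bigl\|\tau_{t+\Delta s}e-\frac{\mu'(s)}{\mu(s)}e'\Bigr\|\lesssim T/R\qquad(s\in G).
\]
For $s,\tilde s\in G$, there is therefore a real $\beta\approx1$ such that
\[ \|\tau_{t+\Delta s}e-\beta\tau_{t+\Delta\tilde s}e\|\lesssim T/R. \]
Here $|\Delta(s-\tilde s)|\le1$ and $\|\tau_{t+\Delta\tilde s}e\|\approx1$. Lemma \ref{trans}(b) implies that $|\Delta(s-\tilde s)|\lesssim T/R$, that is, $|s-\tilde s|\lesssim R^{j-1}$. Hence $\mathbb P(G)\le C/R$.

Finally, apply Jensen's inequality on $G$ and on its complement, and use \eqref{massG}:
\[
K_j^\theta(z)\ge\EE[\rho\chi_G]\log\frac1{\mathbb P(G)}-\log2\ge\log R-C_0.\qedhere
\]
\end{proof}

\section{Counting directions: Proof of Lemma \ref{count}}\label{s-count}

\begin{proof}
Put $\epsilon_0=\min(1,2^{-33}\epsilon c_*)$, and choose $B$ so that
\[ \beta:=R\exp(-B)\le\tfrac12\epsilon_0R^{-33}. \]
Define costs and weights by
\[
c_j(\theta):=a\chi_{\mathcal C_\theta}(j)+B\chi_{\mathcal N_\theta}(j)+\epsilon\sum_{k\ge0}2^{-k-1}o_{j+k}(\theta),\qquad
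W_J(\theta):=\exp\Bigl(-\sum_{j\ge J}c_j(\theta)\Bigr).
\]
We will prove that, for all $J\ge1$,
\begin{equation}\label{kraft}
\sum_{\theta\in\Theta'}W_J(\theta)\le1\qquad\text{whenever }\Theta'\subseteq\Theta,\ \operatorname{diam}\Theta'\le\tfrac12R^{-J}.
\end{equation}
The lemma follows from the case $J=1$. Indeed, $\Theta$ splits into $2R$ such sets, and $W_1(\theta)$ is at least the summand in the statement.

We argue by downward induction on $J$. The claim is trivial when $\#\Theta'\le1$, and hence for all large $J$. Suppose that it holds at all levels above $J$, and that $\#\Theta'\ge2$.

By (i), every $\theta\in\Theta'$ has $n_\theta>J+b$. Let $k(\theta)$ be the least $k\ge0$ with $J+k\notin\mathcal N_\theta$. Then $k(\theta)\le b$, so all the levels used below are in the range of (ii) and (iii).

If $k(\theta)\ge k\ge1$, then $W_J(\theta)\le\exp(-Bk)W_{J+k}(\theta)$. Splitting $\Theta'$ into $R^k$ sets of diameter at most $R^{-J-k}/2$, we get from the induction hypothesis that
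\begin{equation}\label{wait}
\sum_{\theta\in\Theta':\,k(\theta)\ge k}W_J(\theta)\le\beta^k.
\end{equation}
We may therefore assume that some $\theta_0\in\Theta'$ has $k(\theta_0)=0$.

Call $\theta\in\Theta'$ \emph{near} if $|\theta-\theta_0|\le R^{-J-1}/4$, and \emph{far} otherwise. The induction hypothesis at level $J+1$ applies to the set of near slopes. If no slope is far, we are done.

Otherwise, choose a far slope $\theta_1$ with the least value of $k:=k(\theta_1)$. Every $\theta\in\Theta'$ is at distance at least $R^{-J-1}/8\ge R^{-J-2}$ from one of $\theta_0$ and $\theta_1$. There are two cases.

\emph{Case 1: $k=0$.} By (iii), every $\theta\in\Theta'$ with $k(\theta)=0$ has $J\in\mathcal C_\theta$. By \eqref{cover}, these slopes split into at most $C_UR^d$ sets of diameter at most $R^{-J-1}/2$. Their total weight is thus at most $C_UR^d\exp(-a)=1/2$. By \eqref{wait}, the remaining slopes have total weight at most $\beta\le1/2$.

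\emph{Case 2: $k\ge1$.} Apply (ii) either with $\theta'=\theta_0$ at level $J$, or with $\theta'=\theta_1$ at level $J+k$. Every $\theta\in\Theta'$ then satisfies
\[ o_J(\theta)\ge2^{-32}c_*\qquad\text{or}\qquad o_{J+k}(\theta)\ge c_*(2R^k)^{-32}. \]
In either event, $c_J(\theta)\ge\lambda:=\epsilon_0R^{-33k}$. The near slopes therefore have total weight at most $\exp(-\lambda)\le1-\lambda/2$. By \eqref{wait} and the minimality of $k$, the far slopes have total weight at most $\beta^k\le\lambda/2$.

In both cases the total is at most $1$, which proves \eqref{kraft}.
\end{proof}

\section{Proof of Lemma \ref{compare}}\label{s-compare}

\noindent Parts (a) and (b) adapt the exponential good-$\lambda$ argument of \cite[Section 2]{DD}. To retain cancellation, we use the Calder\'on--Zygmund decomposition associated with the grand maximal function.

\begin{proof}
Let $h\in L^p(\RR)$ take values in $\mathbb C$ or in a finite-dimensional space $\ell^\nu$, and write $|\cdot|$ for the norm. Let $h^*$ be its grand maximal function and $Hh$ its Hilbert transform. For $\lambda>0$, the set $\Omega=\{h^*>\lambda\}$ is open and has finite measure. We claim that
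\begin{equation}\label{cz}
\int_{\RR\setminus\Omega}|Hh|^\nu\le(C\nu)^\nu\int\min(h^*,\lambda)^\nu.
\end{equation}

Take a Whitney decomposition of $\Omega$ into intervals $Q$ with centres $y_Q$. Let $\phi_Q$ be the usual smooth partition of unity, with $\phi_Q$ supported in $\frac98Q$. Put
\[
c_Q=\frac{\int h\phi_Q}{\int\phi_Q},\qquad h_Q=(h-c_Q)\phi_Q,\qquad h_0=h-\sum_Qh_Q.
\]
There is a point outside $\Omega$ within distance $O(|Q|)$ of $Q$, so $|c_Q|\lesssim\lambda$. Also $|h|\lesssim h^*$ almost everywhere. Hence $|h_0|\lesssim\min(h^*,\lambda)$. Since $H$ has norm $O(\nu)$ on $L^\nu$, the contribution of $h_0$ satisfies \eqref{cz}.

For $x\notin\Omega$, the function
\[ y\longmapsto\phi_Q(y)\Bigl(\frac1{x-y}-\frac1{x-y_Q}\Bigr) \]
has Lipschitz constant $O(|x-y_Q|^{-2})$. As $h_Q$ has mean zero, we obtain
\[ |Hh_Q(x)|\lesssim\lambda\,\frac{|Q|^2}{(|Q|+|x-y_Q|)^2}. \]
The sum of these fractions has $L^\nu$ norm $O(\nu|\Omega|^{1/\nu})$. This follows by duality, because the Hardy--Littlewood maximal operator has norm $O(\nu)$ on $L^{\nu'}$. Thus \eqref{cz} holds.

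Now let $f$ be a function on $\RR^2$ with values in the same space, and put $G=f_V^*$. Apply \eqref{cz} on every line with slope in $V$. By Chebyshev's inequality,
\[
\bigl|\{\max_{\theta\in V}|\HH_\theta f|>2C\nu\lambda\}\bigr|
\le|\{G>\lambda\}|+N2^{-\nu}\lambda^{-\nu}\int\min(G,\lambda)^\nu.
\]
Here $N2^{-\nu}\le1$ and $\nu-p\ge2$. Integration against $\lambda^{p-1}d\lambda$ gives
\[ \bigl\|\max_{\theta\in V}|\HH_\theta f|\bigr\|_p\lesssim\nu\|G\|_p. \]
In the scalar case this is (a). For (b), it suffices to consider finite sequences $f=(f_k)$. We have $G\le2\MM_V|f|$ and
\[
\Bigl(\sum_k(\HH_Vf_k)^\nu\Bigr)^{1/\nu}\le N^{1/\nu}\max_{\theta\in V}|\HH_\theta f|\le2\max_{\theta\in V}|\HH_\theta f|,
\]
so (b) follows as well.

For (c), we may take $f\ge0$ smooth and compactly supported. On each line of slope $\theta$, the function $f+i\HH_\theta f$ is the boundary value of a function $\Psi$ in the Hardy space of the upper half-plane. The real part of $\Psi$ is the Poisson integral of $f$, which dominates a constant multiple of the centred averages of $f$. By subharmonicity, $|\Psi|^{p/2}$ is at most the Poisson integral of its boundary values. Consequently,
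\[ \MM_Vf\lesssim\Bigl[\MM_V\bigl((f+\HH_Vf)^{p/2}\bigr)\Bigr]^{2/p}. \]
The $L^2$ bound in \eqref{katz} gives
\[ \|\MM_Vf\|_p\lesssim L^{2/p}\|f+\HH_Vf\|_p. \]
Since $\|\HH_V\|_{p\to p}\ge1$, this proves (c).
\end{proof}

\end{document}
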